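\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pd}{\partial}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathsf D}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\title[The dispersionless KP equation]{On the dispersionless KP equation at optimal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the dispersionless Kadomtsev--Petviashvili equation on $\R^2$ is locally well-posed in $H^{s,0}$, and in $H^s$, if and only if $s>\frac74$. Well-posedness also holds in a scale invariant Besov space with exactly $\frac74$ derivatives in $x$ and none in $y$. The main tool is a Strichartz estimate without loss for the linear flow on a rough solution, which relies on transverse dispersion alone.
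\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the initial value problem for the dispersionless Kadomtsev--Petviashvili (dKP) equation
\begin{equation}\label{dKP}
\left\{
\begin{array}{l}
\pd_tu+u\pd_xu+\pd_x^{-1}\pd_y^2u=0,\qquad u:\R_t\times\R_x\times\R_y\to\R,\\
u(0,x,y)=u_0(x,y).
\end{array}
\right.
\end{equation}
Here $(k,\eta)$ is dual to $(x,y)$, and $\pd_x^{-1}$ has symbol $(ik)^{-1}$. The change $(x,u)\mapsto(-x,-u)$ reverses the sign of the last term, so there is no distinction between types I and II. In nonlinear acoustics \eqref{dKP} is the two-dimensional Khokhlov--Zabolotskaya equation \cite{ZK}, and in transonic flow it is the Lin--Reissner--Tsien equation \cite{LRT}. Its smooth solutions can break in finite time; see \cite{MS,GKE}.

The energy method solves \eqref{dKP} locally in $H^s(\R^2)$ for $s>2$; see \cite{Kato,IN,LPS}. Much rougher data are allowed once a dispersive term $\pm|D_x|^\gamma\pd_xu$ is added. For KP-II, where $\gamma=2$, Bourgain \cite{B} reached $L^2$, and Hadac \cite{H} extended the semilinear theory to $\gamma>\frac43$. For weaker dispersion, Linares, Pilod and Saut \cite{LPS}, following Kenig \cite{Ke}, proved well-posedness with $s>2-\frac\gamma4$ derivatives in $x$ and some transverse regularity, for $0<\gamma\le2$. This gain disappears as $\gamma\to0$. To our knowledge no result below the threshold $s>2$ was available for \eqref{dKP}, and the optimal exponent was unknown.

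Differentiating in $x$ turns \eqref{dKP} into the quasilinear wave equation
\[
u_{xt}+uu_{xx}+u_{yy}=-u_x^2 .
\]
For such equations, with data on a spacelike plane, the work of Bahouri--Chemin \cite{BC}, Tataru \cite{T} and Klainerman--Rodnianski \cite{KR} led to the theorem of Smith and Tataru \cite{ST}. In two space dimensions it gives well-posedness in $H^s\times H^{s-1}$ for $s>\frac74$. Counterexamples are due to Lindblad \cite{L} in three dimensions and Ohlmann \cite{O} in two. These results do not cover \eqref{dKP}. The planes $t=\mathrm{const}$ are characteristic, the speed of propagation is infinite, and the spaces $H^{s,0}=L^2_yH^s_x$ that are natural for KP equations impose no regularity in $y$.

Our purpose is to find the exact threshold for \eqref{dKP}. With $P_N$ the dyadic projections in the $x$ variable, put
\[
\|f\|_{\dot B^s}=\sum_{N\in2^\Z}N^s\|P_Nf\|_{L^2(\R^2)},\qquad B=L^2\cap\dot B^{7/4}.
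\]
We prove the following.
\begin{itemize}
\item The problem is locally well-posed in $B$, with lifespan at least $c\|u_0\|_{\dot B^{7/4}}^{-4/3}$.
\item It is locally well-posed in $H^{s,0}$ and in $H^s$ for every $s>\frac74$.
\item There are $C_0^\infty$ data, arbitrarily small in $H^{7/4}(\R^2)$, whose solutions break in an arbitrarily short time.
\end{itemize}
The space $\dot B^{7/4}$ is critical. Indeed, both
\begin{equation}\label{scal}
u\mapsto\delta^{-1}u(t,\delta x,\delta^{1/2}y)\qquad\text{and}\qquad u\mapsto\mu\,u(\mu t,x,\mu^{1/2}y)
\end{equation}
are symmetries of \eqref{dKP}. The first leaves time and, for dyadic $\delta$, the $\dot B^{7/4}$ norm unchanged. The second multiplies this norm by $\mu^{3/4}$. Data in $B$ need not be bounded or continuous. We do not treat the three-dimensional equation.

The argument has three parts. In Section 2 we prove a Strichartz estimate for the linear equation whose transport coefficient is a solution. The general plan is that of \cite{ST}: we switch the nonlinearity on with a time cutoff, attach wave packets to characteristic surfaces, and count their overlaps. As in \cite{KR,ST}, the curvature of the surfaces is controlled by a Raychaudhuri equation; for the geometry behind it in the case of \eqref{dKP}, see \cite{DMT}. To avoid any loss of derivatives and any use of regularity in $y$, we work with surfaces of all slopes that are global in $y$, and show that at each time they intersect like straight lines. Section 3 deduces a priori bounds from an estimate for the linearized equation. Section 4 contains the precise statement of the well-posedness theorem and its proof. The counterexample is given in the appendix.

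\section{Strichartz Estimates}

Let $\rho$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set $P_{\le N}=\rho(D_x/N)$ and $P_N=P_{\le N}-P_{\le N/2}$. The \emph{spectrum} of a function is the support of its Fourier transform in $x$. We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, and $L^qL^p$ for $L^q_tL^p_{xy}$. Equations are understood in Duhamel form with respect to the unitary group $U(t)=\exp(-t\pd_x^{-1}\pd_y^2)$. The kernels of the projections give
\begin{equation}\label{elem}
\|(1-P_{\le N})b\|_\infty\ls N^{-1}\|b_x\|_\infty,\qquad \|[b,\pd_xP_N]f\|_2\ls\|b_x\|_\infty\|f\|_2 .
\end{equation}

Let $\tau>0$ be a small absolute constant, to be fixed in this section and the next. Implicit constants do not depend on $\tau$. Put $t_0=-2\tau$ and $I=[t_0,\tau]$. Choose a smooth $\chi:I\to[0,1]$ with $\chi(t_0)=0$, $\chi=1$ on $[-\tau,\tau]$ and $|\chi'|\le2/\tau$. Throughout the section, $v\in C(I;H^\infty(\R^2))$ is a real solution of
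\begin{equation}\label{cut}
v_t+\chi vv_x+\pd_x^{-1}v_{yy}=0
\end{equation}
such that
\begin{equation}\label{hyp}
\sup_{t\in I}\|v(t)\|_{\dot B^{7/4}}+\|h\|_{L^4(I)}\le\tau,\qquad h(t):=\|v_x(t)\|_\infty .
\end{equation}
Let $\LL=\pd_t+\chi v\pd_x+\pd_x^{-1}\pd_y^2$. The main result of the section is the following.

\begin{theorem}\label{str}
If $\tau$ is small enough, then for all dyadic $N$ and all $w\in C(I;H^1)$ with $\LL w\in L^1L^2$,
\begin{equation}\label{eq:str}
\|P_Nw\|_{L^4L^\infty}\ls N^{3/4}\big(\|w(t_0)\|_2+\|\LL w\|_{L^1L^2}\big).
\end{equation}
\end{theorem}

The constant does not depend on $v$, and the power of $N$ is that of the free estimate
\begin{equation}\label{free}
\|P_NU(t)f\|_{L^4L^\infty}\ls N^{3/4}\|f\|_2 .
\end{equation}
We obtain \eqref{free} by the partial Fourier transform argument of Gr\"unrock, Panthee and Drumond Silva \cite{GPS}. For fixed $k$, the function $\mathcal F_xU(t)f(k,\cdot)=e^{i(t/k)\pd_y^2}\mathcal F_xf(k,\cdot)$ is a one-dimensional Schr\"odinger wave in the time $t/k$. Its $L^4_tL^\infty_y$ norm is therefore $\ls|k|^{1/4}\|\mathcal F_xf(k,\cdot)\|_{L^2_y}$; see \cite{GV}. Minkowski's inequality and Cauchy--Schwarz on $|k|\sim N$ give \eqref{free}.

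We also need the frequency localized form of \eqref{cut}. For a given $N$ write $f_\lo=P_{\le N/16}f$ and $f_\hi=f-f_\lo$. Since $P_Nv_\lo=P_N(v_\lo^2)=0$, we have
\begin{equation}\label{para}
\begin{gathered}
(\pd_t+\chi v_\lo\pd_x+\pd_x^{-1}\pd_y^2)P_Nv=\chi F_N,\\
F_N=[v_\lo,\pd_xP_N]v_\hi-\tfrac12\pd_xP_N(v_\hi^2).
\end{gathered}
\end{equation}
The spectrum of $F_N$ lies in $|k|\le4N$, and \eqref{elem} gives
\begin{equation}\label{FN}
\|F_N\|_2\ls h\|v_\hi\|_2\le h\sum_{N'\ge N/8}\|P_{N'}v\|_2 .
\end{equation}

The first symmetry in \eqref{scal} preserves \eqref{cut} and \eqref{hyp}. We shall therefore construct the parametrix only at frequency one.

\subsection{Characteristic surfaces}

Let $p$ be the kernel of $P=P_{\le1/16}$, and set $a=\chi Pv$. Then $|a_x|+|a-\chi v|\ls h$. Define
\[
R:=a_{xt}+(aa_x)_x+a_{yy}=\chi'Pv_x+\tfrac12\chi^2\pd_x^2\big((Pv)^2-P(v^2)\big),
\]
where the second equality follows from \eqref{cut}. As in \cite{CET}, we use the identity
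\[
P(v^2)-(Pv)^2=\frac12\iint p(x-s)p(x-s')\big(v(s)-v(s')\big)^2\,ds\,ds',
\]
and let the derivatives fall on the kernels. This gives a Schwartz function $q$ on $\R^2$ such that, with $t$ and $y$ suppressed,
\begin{equation}\label{R}
\begin{split}
R(x)={}&\chi'\int p'(-r)\big(v(x+r)-v(x)\big)\,dr\\
&+\chi^2\iint q(r,r')\big(v(x+r)-v(x+r')\big)^2\,dr\,dr' .
\end{split}
\end{equation}
In particular $|R|\ls|\chi'|h+h^2$, so that $\|R\|_{L^1L^\infty}\ls\tau^{3/4}$.

For $(\theta,\alpha)\in\R^2$ let $X=X_{\theta,\alpha}(t,y)$ solve
\begin{equation}\label{eik}
X_t=X_y^2+a(t,X,y),\qquad X(t_0,y)=\alpha+\theta y .
\end{equation}
The rays $Y=Y_{\theta,\alpha}(t,\beta)$ are given by $Y_t=-2X_y(t,Y)$ and $Y(t_0,\beta)=\beta$. The derivative along them is $\DD=\pd_t-2X_y\pd_y$. For a function $f(t,x,y)$ we write $f|_X=f(t,X(t,y),y)$. Finally, fix $C$ with $|a_x|\le Ch$ and put $H(t)=1+Ch(t)$. By \eqref{hyp},
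\begin{equation}\label{H}
\int_IH^2\,dt\ls\tau .
\end{equation}

\begin{lemma}\label{geo}
The solution of \eqref{eik} exists on $I\times\R$, is smooth in $y$, and has bounded slope $X_y$. Moreover:
\begin{enumerate}
\item[(i)] $|X_{yy}|\le H(t)$ and $\frac12\le\pd_\beta Y\le2$.
\item[(ii)] $X_{\theta,\alpha}-X_{\theta,\alpha'}=b\,(\alpha-\alpha')$, with $\frac12\le b(t,y)\le2$.
\item[(iii)] If $X^j=X_{\theta_j,\alpha_j}$ and $\theta_1\ne\theta_2$, there is a curve $y_{12}(t)$ such that
\[
X^1-X^2=b\,(\theta_1-\theta_2)\big(y-y_{12}(t)\big),\qquad \tfrac12\le b(t,y)\le2,
\]
and $y_{12}'=-(X^1_y+X^2_y)(t,y_{12})$.
\end{enumerate}
\end{lemma}

\begin{proof}
All spatial derivatives of $a$ are bounded. Hence the method of characteristics gives a smooth solution with bounded slope as long as $\pd_\beta Y=\exp(-2\int X_{yy}\,dt)$ stays away from zero. On this interval, \eqref{eik} yields
\begin{align*}
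\DD X_{yy}&=2X_{yy}^2+\big(a_xX_{yy}+a_{yy}+2X_ya_{xy}+X_y^2a_{xx}\big)\big|_X,\\
\DD(a_x|_X)&=\big(a_{xt}+aa_{xx}-2X_ya_{xy}-X_y^2a_{xx}\big)\big|_X .
\end{align*}
Adding these, we find that $z=X_{yy}+a_x|_X$ satisfies
\begin{equation}\label{ray}
\DD z=(2z-3a_x|_X)\,z+R|_X,\qquad z(t_0)=0 .
\end{equation}
The initial condition uses $\chi(t_0)=0$. While $|z|\le1$, Gronwall's inequality gives $|z|\ls\tau^{3/4}$. By continuity, $|z|\le1$, $|X_{yy}|\le H$ and $\pd_\beta Y=e^{O(\tau)}$ on all of $I$. This proves existence and (i).

The difference $\Delta=X^1-X^2$ of two solutions satisfies
\[
\Delta_t-(X^1_y+X^2_y)\Delta_y=O(h)\,\Delta .
\]
Let $Z(t,\beta)$ be the flow of $-(X^1_y+X^2_y)$ with $Z(t_0,\beta)=\beta$. Then $\pd_\beta Z=e^{O(\tau)}$ by (i), and
\[
\Delta(t,Z(t,\beta))=e^{O(\tau)}\big(\alpha_1-\alpha_2+(\theta_1-\theta_2)\beta\big).
\]
This gives (ii). It also gives (iii), with $y_{12}$ the trajectory issued from the zero of $\Delta(t_0,\cdot)$.
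\end{proof}

The next lemma takes the place of the dispersive inequality.

\begin{lemma}\label{count}
For all points $(t,x,y)$ and $(t',x',y')$ of $I\times\R^2$ with $t\ne t'$,
\[
\iint\la x-X_{\theta,\alpha}(t,y)\ra^{-4}\la x'-X_{\theta,\alpha}(t',y')\ra^{-2}\,d\alpha\,d\theta\ls|t-t'|^{-1/2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{geo}(ii), for each $\theta$ there is a unique $\alpha(\theta)$ such that $X_{\theta,\alpha(\theta)}(t,y)=x$. Put $Q(\theta)=X_{\theta,\alpha(\theta)}(t',y')$. By (ii) again, the integral in $\alpha$ is $\ls\la x'-Q(\theta)\ra^{-2}$. After a summation over dyadic $\sigma\ge1$, it suffices to show that
\begin{equation}\label{sub}
\big|\{\theta:|Q(\theta)-x'|\le\sigma\}\big|\ls\big(\sigma/|t-t'|\big)^{1/2}.
\end{equation}

Take $\theta_1<\theta_2<\theta_3$ in this set, with both gaps at least $\vartheta$, and let $X^j=X_{\theta_j,\alpha(\theta_j)}$. Since $X^3-X^1=(X^3-X^2)+(X^2-X^1)$, part (iii) shows that $y_{13}$ lies between $y_{12}$ and $y_{23}$ at all times. The function $d=y_{12}-y_{23}$ vanishes at time $t$, and
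\[
d'=(X^2_y+X^3_y)(y_{23})-(X^1_y+X^2_y)(y_{12})=(X^3_y-X^1_y)(y_{13})+O(H)\,d .
\]
By (iii), $(X^3_y-X^1_y)(y_{13})\ge\frac12(\theta_3-\theta_1)\ge\vartheta$. Hence $|d(t')|\ge\frac12\vartheta|t-t'|$.

On the other hand, (iii) at the point $(t',y')$ gives
\[
\tfrac12\vartheta|y'-y_{12}(t')|\le|Q(\theta_1)-Q(\theta_2)|\le2\sigma,
\]
and likewise for $y_{23}$. Thus $|d(t')|\le8\sigma/\vartheta$, and so $\vartheta^2\le16\sigma/|t-t'|$. Any set of measure greater than $3\vartheta$ contains such a triple, and \eqref{sub} follows.
\end{proof}

\subsection{Regularity along the surfaces}

Although \eqref{hyp} says nothing about derivatives in $y$, the energy flux controls one derivative tangent to each surface. For $X=X_{\theta,\alpha}$ set
\[
G_r(t,y)=v(t,X+r,y)-v(t,X,y),\qquad E_{\theta,\alpha}(t)=\int\la r\ra^{-3}\|\pd_yG_r(t)\|_{L^2_y}\,dr .
\]

\begin{lemma}\label{flux}
Uniformly in $(\theta,\alpha)$, the function $E=E_{\theta,\alpha}$ satisfies $\|E\|_{L^2(I)}\ls\tau$, and
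\begin{equation}\label{tang}
\|\pd_y(a|_{X+r}-a|_X)\|_{L^2_y}\ls\la r\ra^3E(t),\qquad \|X_{yyy}\|_{L^2_y}\ls1+E(t).
\end{equation}
\end{lemma}

\begin{proof}
Let $w=P_Nv$ and $b=\chi v_\lo$. Differentiate \eqref{para} in $x$ and multiply by $w_x$:
\[
\tfrac12\pd_t(w_x^2)+\tfrac12\pd_x(bw_x^2-w_y^2)+\pd_y(w_xw_y)=\chi w_x\pd_xF_N-\tfrac12b_xw_x^2 .
\]
We integrate over $\{t\in I,\ x<X+r\}$. By \eqref{eik}, the integrand on the lateral boundary is
\[
-\tfrac12\big(\pd_y(w|_{X+r})\big)^2+\tfrac12\big(b|_{X+r}-a|_X\big)\,w_x^2|_{X+r}.
\]
By \eqref{elem}, $\big|b|_{X+r}-a|_X\big|\ls h(N^{-1}+\la r\ra)$. Bernstein's inequality in $x$ gives $\int w_x^2|_{X+r}\,dy\ls N\|w_x\|_2^2$. Finally, \eqref{hyp} and \eqref{FN} give $\|w_x\|_2\ls\tau N^{-3/4}$ and $\|\pd_xF_N\|_2\ls h\tau N^{-3/4}$. Therefore
\begin{equation}\label{fl}
\|\pd_y(P_Nv|_{X+r})\|_{L^2(I\times\R)}\ls\tau N^{-3/4}(1+N\la r\ra)^{1/2}.
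\end{equation}

The sum of \eqref{fl} over $N\ge1$ is $\ls\tau\la r\ra^{1/2}$. For $N<1$, let $m_N$ be the kernel of $P_{\le2N}$. Then
\[
w|_{X+r}-w|_X=\int\big(m_N(r-s)-m_N(-s)\big)\,w|_{X+s}\,ds,
\]
and
\[
\int|m_N(r-s)-m_N(-s)|\,(1+N\la s\ra)^{1/2}\,ds\ls N\la r\ra^{3/2}.
\]
So such a frequency contributes $O(\tau N^{1/4}\la r\ra^{3/2})$ to the norm of $\pd_yG_r$. In total $\|\pd_yG_r\|_{L^2(I\times\R)}\ls\tau\la r\ra^{3/2}$, and hence $\|E\|_{L^2(I)}\ls\tau$.

Next, we have
\[
a|_{X+r}-a|_X=\chi\int\big(p(r-s)-p(-s)\big)G_s\,ds,\qquad a_x|_X=\chi\int p'(-s)G_s\,ds .
\]
These give the first bound in \eqref{tang}, and $\|\pd_y(a_x|_X)\|_{L^2_y}\ls E$. From \eqref{R} and $|G_r|\le h|r|$ we get $\|\pd_y(R|_X)\|_{L^2_y}\ls(|\chi'|+h)E$. Differentiating \eqref{ray} gives
\[
\DD z_y=(2X_{yy}+4z-3a_x|_X)z_y-3z\,\pd_y(a_x|_X)+\pd_y(R|_X).
\]
We integrate this along the rays and use Lemma \ref{geo}(i), obtaining
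\[
\|z_y(t)\|_{L^2_y}\ls\int_I(1+|\chi'|+h)E\,dt\ls1 .
\]
Since $X_{yyy}=z_y-\pd_y(a_x|_X)$, the proof is complete.
\end{proof}

\subsection{A trace estimate}

The following lemma provides the almost orthogonality of the error terms of the parametrix.

\begin{lemma}\label{trace}
If $f\in L^2(\R^2)$ has spectrum in $\frac18\le|k|\le5$, then for each $t\in I$,
\[
\iint\big\|f(X_{\theta,\alpha}(t,\cdot),\cdot)\big\|_{H^{-1}(\R)}^2\,d\theta\,d\alpha\ls H(t)^{1/2}\|f\|_2^2 .
\]
\end{lemma}

\begin{proof}
Consider first a family of curves $x=\gamma_{\theta,\alpha}(y)$ with $|\gamma''|\le1$ that satisfies the comparison bounds in Lemma \ref{geo}(ii) and (iii). We prove the estimate for this family, with an absolute constant.

For $n,j,m\in\Z$ let $\Omega_{njm}$ be the set of $(\theta,\alpha)$ with $\lfloor\gamma(n)\rfloor=j$ and $\lfloor\gamma'(n)\rfloor=m$. Two curves with parameters in this set differ by at most $3$ at $y=n\pm1$. One of these two points is at distance at least $1$ from their crossing, so (iii) gives $|\theta-\theta'|\le6$. Together with (ii), this shows that $|\Omega_{njm}|\ls1$.

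Let $g_n=g_0(\cdot-n)$ be a smooth partition of unity on $\R$, with $g_0$ supported in $(-1,1)$. Put
\[
f_{nm}(x,y)=g_n(y)\,f(x+m(y-n),y).
\]
For $(\theta,\alpha)\in\Omega_{njm}$, the function $\omega(y)=\gamma(y)-j-m(y-n)$ and its derivative are $O(1)$ on $|y-n|\le1$. If $\kappa$ is the kernel of $P_{\le8}$, then
\[
g_n(y)f(\gamma(y),y)=\int\kappa\big(j+\omega(y)-x\big)f_{nm}(x,y)\,dx .
\]
Hence, for $\psi\in H^1(\R)$,
\[
\Big|\int g_nf(\gamma,\cdot)\,\psi\,dy\Big|\ls\|\psi\|_{H^1(n-1,n+1)}\int\la x-j\ra^{-2}\|f_{nm}(x,\cdot)\|_{H^{-1}}\,dx .
\]
We sum over $n$ by Cauchy--Schwarz, take the supremum over $\psi$, and integrate over the sets $\Omega_{njm}$. This gives
\begin{align*}
\iint\|f(\gamma,\cdot)\|_{H^{-1}}^2\,d\theta\,d\alpha&\ls\sum_{n,j,m}\int\la x-j\ra^{-2}\|f_{nm}(x,\cdot)\|_{H^{-1}}^2\,dx\\
&\ls\sum_n\iint|\widehat{g_nf}(k,\eta)|^2\sum_m\la\eta+mk\ra^{-2}\,dk\,d\eta\ls\|f\|_2^2 .
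\end{align*}
The last step uses $|k|\ge\frac18$.

Now let $\ell=H(t)^{-1/2}\le1$. We apply this estimate to the curves $X_{\theta,\alpha}(t,\ell y)$, with parameters $(\ell\theta,\alpha)$, and to the function $f(x,\ell y)$. For $F$ on $\R$ one has $\|F\|_{H^{-1}}^2\le\ell\|F(\ell\,\cdot)\|_{H^{-1}}^2$. Also $d\theta=\ell^{-1}d(\ell\theta)$, and $f(x,\ell y)$ has squared norm $\ell^{-1}\|f\|_2^2$. The resulting constant is $O(\ell^{-1})$, as claimed.
\end{proof}

\subsection{The parametrix}

\begin{prop}\label{par}
Let $f\in L^2$ have spectrum in $\frac12\le|k|\le2$. There is $W\in C^1(I;H^\infty)$, with spectrum in $\frac14\le|k|\le4$, such that
\[
\|W\|_{L^4L^\infty}\ls\|f\|_2,\qquad \|W(t_0)-f\|_2+\|\LL W\|_{L^1L^2}\ls\tau\|f\|_2 .
\]
\end{prop}

\begin{proof}
Fix a real, nonzero $g\in C_0^\infty(-1,1)$. Let $\varphi$ be real and even, with $\widehat\varphi\in C_0^\infty(\{\frac14<|k|<4\})$, and let $\Phi$ be its Schwartz antiderivative. For $\nu=(\theta,\alpha,\beta)\in\R^3$ put
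\[
\psi_\nu(t,x,y)=\varphi\big(x-X_{\theta,\alpha}(t,y)\big)\,g\big(y-Y_{\theta,\alpha}(t,\beta)\big).
\]
The Fourier transform of $\psi_\nu(t_0)$ is $\widehat\varphi(k)\,\widehat g(\eta+\theta k)\,e^{-i\alpha k-i\beta(\eta+\theta k)}$. By Plancherel's theorem in $\alpha$ and $\beta$, the operator $f\mapsto\int\la f,\psi_\nu(t_0)\ra\,\psi_\nu(t_0)\,d\nu$ is the multiplier with symbol
\[
|\widehat\varphi(k)|^2\int|\widehat g(\eta+\theta k)|^2\,d\theta=C_g\,|\widehat\varphi(k)|^2/|k| .
\]
Choose $\varphi$ so that this equals $1$ for $\frac12\le|k|\le2$. Let $c(\nu)$ be $\la f,\psi_\nu(t_0)\ra$ restricted to a ball in $\R^3$, and define
\[
W=\int c(\nu)\,\psi_\nu\,d\nu .
\]
Then $\|c\|_{L^2}\le\|f\|_2$. If the ball is large enough, $\|W(t_0)-f\|_2\le\tau\|f\|_2$.

\emph{The $L^4L^\infty$ bound.} We integrate first in $\beta$, using Lemma \ref{geo}(i), and then apply Lemma \ref{count}. This gives
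\[
\int|\psi_\nu(t,x,y)|\,|\psi_\nu(t',x',y')|\,d\nu\ls|t-t'|^{-1/2}.
\]
For $F\in L^{4/3}L^1$, the Hardy--Littlewood--Sobolev inequality then yields
\[
\int\Big|\iiint F\psi_\nu\Big|^2d\nu\ls\iint\frac{\|F(t)\|_1\|F(t')\|_1}{|t-t'|^{1/2}}\,dt\,dt'\ls\|F\|_{L^{4/3}L^1}^2 .
\]
By duality, $\|W\|_{L^4L^\infty}\ls\|c\|_{L^2}$.

\emph{The error.} Write $W=\iint\varphi(x-X)A\,d\theta\,d\alpha$, where
\[
A=A_{\theta,\alpha}(t,y)=\int c(\theta,\alpha,\beta)\,g(y-Y)\,d\beta,\qquad c_{\theta,\alpha}=\|c(\theta,\alpha,\cdot)\|_{L^2_\beta}.
\]
We have
\[
\DD A=2\int c\,\big(X_y(t,Y)-X_y(t,y)\big)\,g'(y-Y)\,d\beta .
\]
Schur's test and Lemma \ref{geo}(i) therefore give
\begin{equation}\label{A}
\|A\|_{H^3_y}\ls c_{\theta,\alpha},\qquad \|\DD A\|_{H^1_y}\ls H\,c_{\theta,\alpha}.
\end{equation}
Let $\LL_a=\pd_t+a\pd_x+\pd_x^{-1}\pd_y^2$. By \eqref{eik}, $\LL_a\big(\varphi(x-X)A\big)=e_{\theta,\alpha}(t,x-X,y)$, where
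\[
e_{\theta,\alpha}(t,r,y)=\varphi'(r)\,(a|_{X+r}-a|_X)A+\varphi(r)\,(\DD A-X_{yy}A)+\Phi(r)A_{yy}.
\]
The coefficients $a|_{X+r}-a|_X$ and $X_{yy}$ are bounded by $H|r|$ and $H$, and their derivatives satisfy \eqref{tang}. With \eqref{A} and $H^1(\R)\subset L^\infty$, we obtain
\[
\|e_{\theta,\alpha}(t,r,\cdot)\|_{H^1_y}\ls\la r\ra^{-2}\big(H(t)+E_{\theta,\alpha}(t)\big)c_{\theta,\alpha}.
\]

The spectrum of $\LL_aW$ lies in $\frac18\le|k|\le5$. For a real $f^*\in L^2$ with spectrum in this set,
\[
\iint\LL_aW\,f^*\,dx\,dy=\int dr\iint d\theta\,d\alpha\int e_{\theta,\alpha}(t,r,y)\,f^*(X+r,y)\,dy .
\]
We apply Lemma \ref{trace} to $f^*(\cdot+r,\cdot)$ and conclude that
\[
\|\LL_aW(t)\|_2\ls H^{1/4}\Big(\iint(H+E_{\theta,\alpha})^2c_{\theta,\alpha}^2\,d\theta\,d\alpha\Big)^{1/2}.
\]
Cauchy--Schwarz in $t$, \eqref{H} and Lemma \ref{flux} give $\|\LL_aW\|_{L^1L^2}\ls\tau\|c\|_{L^2}$.

The same duality argument, with $\varphi'(r)A$ in place of $e_{\theta,\alpha}$, shows that $\|W_x(t)\|_2\ls H^{1/4}\|c\|_{L^2}$. Since $\LL W-\LL_aW=(\chi v-a)W_x$ and $|\chi v-a|\ls h$, this difference is also $O(\tau\|c\|_{L^2})$ in $L^1L^2$.
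\end{proof}

\subsection{Proof of the Strichartz estimate}

\begin{proof}[Proof of Theorem \ref{str}]
Let $S(t)f$ be the solution of $\LL w=0$, $w(t_0)=f$. It exists in every $H^m$ by the linear energy method. The $L^2$ energy identity shows that $S(t)$ and $S(t)^{-1}$ have norm at most $2$ on $L^2$. Define
\[
K_N=N^{-3/4}\sup_{\|f\|_2\le1}\|P_NS(t)f\|_{L^4L^\infty}.
\]
A general $w$ can be written as
\[
w(t)=S(t)\Big(w(t_0)+\int_{t_0}^tS(s)^{-1}\LL w(s)\,ds\Big).
\]
By Minkowski's inequality,
\begin{equation}\label{duh}
\|P_Nw\|_{L^4L^\infty}\le K_NN^{3/4}\big(\|w(t_0)\|_2+2\|\LL w\|_{L^1L^2}\big).
\end{equation}
It remains to bound $K_N$ uniformly.

Let $w=S(t)f$ with $f\in H^\infty$ and $\|f\|_2\le1$. The function $P_Nw$ solves the free equation with forcing $\chi P_N\big(v_xw-(vw)_x\big)$. So \eqref{free} gives the crude bound
\begin{equation}\label{crude}
K_N\le C(v)(1+N).
\end{equation}
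Moreover, $\LL P_1w=\chi[v,\pd_xP_1]w+\chi P_1(v_xw)$, which is $O(\tau)$ in $L^1L^2$ by \eqref{elem}. Let $W$ be the parametrix of Proposition \ref{par} for $P_1f$. Then $\widetilde w=P_1w-W$ satisfies
\[
\|\widetilde w(t_0)\|_2+\|\LL\widetilde w\|_{L^1L^2}\ls\tau,\qquad \widetilde w=\sum_{1/4\le N\le4}P_N\widetilde w .
\]
By \eqref{duh}, $K_1\le C_1+C_1\tau\max_{1/4\le N\le4}K_N$ with an absolute constant $C_1$. Rescaling by \eqref{scal}, we get for every $N$
\[
K_N\le C_1+C_1\tau\max_{N/4\le N'\le4N}K_{N'}.
\]
Suppose that $C_1\tau\le\frac18$. Iterating $j$ times and using \eqref{crude} gives
\[
K_N\le2C_1+8^{-j}C(v)(1+4^jN).
\]
Letting $j\to\infty$ completes the proof.
\end{proof}

\section{A Priori Estimates}

Both $v_x$ and $v_y$ solve the linearized equation
\begin{equation}\label{lin}
w_t+\chi\pd_x(vw)+\pd_x^{-1}w_{yy}=0 .
\end{equation}
The two results of this section are an estimate for \eqref{lin} and its consequence for smooth solutions of \eqref{dKP}.

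\begin{lemma}\label{linest}
Let $\tau$ be small enough, and let $v\in C(I;H^\infty)$ satisfy \eqref{cut} and \eqref{hyp}. Every solution $w\in C(I;H^\infty)$ of \eqref{lin} obeys
\[
\sup_{t\in I}\|w(t)\|_{\dot B^{3/4}}+\|w\|_{L^4L^\infty}\ls\|w(0)\|_{\dot B^{3/4}} .
\]
\end{lemma}

\begin{prop}\label{smooth}
There is $c>0$ with the following property. If $u_0\in H^\infty$ and $\|u_0\|_{\dot B^{7/4}}\le M$, then \eqref{dKP} has a solution $u\in C([-T,T];H^\infty)$ with $T=cM^{-4/3}$. On this interval,
\begin{equation}\label{apr}
\|u\|_{L^\infty\dot B^{7/4}}+\|u_x\|_{L^4L^\infty}\ls\|u_0\|_{\dot B^{7/4}},\qquad \|u_y\|_{L^4L^\infty}\ls\|\pd_yu_0\|_{\dot B^{3/4}} .
\end{equation}
\end{prop}

\begin{proof}[Proof of Lemma \ref{linest}]
Since $P_Nw_\lo=P_N(v_\lo w_\lo)=0$, we have
\[
\LL P_Nw=\chi[v,\pd_xP_N]w_\hi-\chi\pd_xP_N(v_\hi w_\lo).
\]
Hence $\|\LL P_Nw\|_2\ls h\|w_\hi\|_2+N\|v_\hi\|_2\|w\|_\infty$. Summing geometric series, we find
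\[
\sum_NN^{3/4}\|\LL P_Nw\|_2\ls h\|w\|_{\dot B^{3/4}}+\|v\|_{\dot B^{7/4}}\|w\|_\infty .
\]
The energy inequality from $t=0$, and Theorem \ref{str} at the frequencies $N/2$, $N$ and $2N$, give
\[
N^{3/4}\|P_Nw\|_{L^\infty L^2}+\|P_Nw\|_{L^4L^\infty}\ls N^{3/4}\big(\|P_Nw(0)\|_2+\|\LL P_Nw\|_{L^1L^2}\big).
\]
Let $\mathcal A<\infty$ be the left side of the asserted inequality. Summing over $N$ and using \eqref{hyp}, we obtain $\mathcal A\ls\|w(0)\|_{\dot B^{3/4}}+\tau\mathcal A$. The last term is absorbed.
\end{proof}

From now on $\tau$ is fixed. We use the classical theory \cite{Kato,IN}, which applies to \eqref{cut} because $U(t)$ is a unitary Fourier multiplier. It gives the following facts.
\begin{itemize}
\item Data in $H^m$, $m\ge3$, have unique local solutions in $C_tH^m$, with
\begin{equation}\label{Hm}
\|v(t)\|_{H^m}\le\|v(0)\|_{H^m}\exp\Big(C_m\Big|\int_0^t\|\nabla v\|_\infty\,dt'\Big|\Big).
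\end{equation}
\item A solution continues as long as this integral is finite.
\item The data whose solutions exist on $I$ form an open subset of $H^3$, on which the solution map into $C(I;H^3)$ is continuous.
\end{itemize}

Suppose also that $v,v'\in C_tL^2$ are solutions with $v_x,v'_x\in L^1L^\infty$. Then the nonlinear terms lie in $L^1L^2$, and the energy identity for the difference gives
\begin{equation}\label{diff}
\|v-v'\|_{L^\infty L^2}\le\|v(0)-v'(0)\|_2\exp\big(C\|v_x\|_{L^1L^\infty}+C\|v'_x\|_{L^1L^\infty}\big).
\end{equation}
The integration by parts in $x$ is legitimate, since for almost every $(t,y)$ both functions are Lipschitz and square integrable in $x$. The same statements hold for \eqref{dKP}, and the $L^2$ norm is conserved.

\begin{proof}[Proof of Proposition \ref{smooth}]
The estimates \eqref{apr} are invariant under the second symmetry in \eqref{scal}. It therefore suffices to solve \eqref{cut} on $I$ with $v(0)=u_0$, when $\|u_0\|_{\dot B^{7/4}}\le\varepsilon$ for a small absolute constant $\varepsilon$. The restriction of $v$ to $[-\tau,\tau]$ then solves \eqref{dKP}.

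Let $\Lambda$ be the set of $\lambda\in[0,1]$ for which the solution $v^\lambda$ of \eqref{cut} with $v^\lambda(0)=\lambda u_0$ belongs to $C(I;H^\infty)$ and satisfies \eqref{hyp}. Clearly $0\in\Lambda$. If $\lambda\in\Lambda$, Lemma \ref{linest} applied to $v^\lambda_x$ and $v^\lambda_y$ shows that $v^\lambda$ satisfies \eqref{apr} on $I$.

For small $\varepsilon$, this improves the constant in \eqref{hyp} to $\tau/2$. The norms in \eqref{hyp} are continuous on $C(I;H^3)$, so $\Lambda$ is open. By \eqref{apr} and \eqref{Hm}, the solutions $v^\lambda$, $\lambda\in\Lambda$, are bounded in every $C(I;H^m)$. Together with \eqref{diff}, this shows that $\Lambda$ is closed. Hence $1\in\Lambda$.
\end{proof}

\section{Local Well-posedness}

We can now state and prove our main result.

\begin{theorem}\label{main}
Let $u_0\in B$ be real, with $\|u_0\|_{\dot B^{7/4}}\le M$, and let $T=cM^{-4/3}$.
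\begin{enumerate}
\item[(i)] The problem \eqref{dKP} has a solution $u\in C([-T,T];B)$, with
\[
\|u\|_{L^\infty\dot B^{7/4}}+\|u_x\|_{L^4L^\infty}\ls\|u_0\|_{\dot B^{7/4}} .
\]
It is unique among solutions $u\in C_tL^2$ with $u_x\in L^1L^\infty$.
\item[(ii)] Let $\mathcal X$ be $B$, $H^{s,0}$ or $H^s(\R^2)$, where $s>\frac74$. If $u_0\in\mathcal X$, then $u\in C([-T,T];\mathcal X)$. The map $u_0\mapsto u$ is continuous from $\{u_0\in\mathcal X:\|u_0\|_{\dot B^{7/4}}\le M\}$ to $C([-T,T];\mathcal X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Uniqueness follows from \eqref{diff}. For the rest we use frequency weights, a variant of the argument of Bona and Smith \cite{BS}. Each space $\mathcal X$ embeds in $B$ and has an equivalent norm
\[
\|f\|_2+\big\|(N^s\|\Pi_Nf\|_2)_{N\ge1}\big\|_{\ell^q}.
\]
For $B$ we take $s=\frac74$, $q=1$ and $\Pi_N=P_N$. For $H^{s,0}$ we take $q=2$ and $\Pi_N=P_N$. For $H^s$ we take $q=2$, and $\Pi_N$ are the isotropic dyadic projections. Let $\Gamma(t)=\|u_x(t)\|_\infty$ in the first two cases, and $\Gamma(t)=\|\nabla u(t)\|_\infty$ in the third.

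The computation \eqref{para}--\eqref{FN} is the same for both kinds of projection. For smooth solutions it gives
\[
\|\Pi_Nu(t)\|_2\le\|\Pi_Nu_0\|_2+C\Big|\int_0^t\Gamma\sum_{N'\ge N/8}\|\Pi_{N'}u\|_2\,dt'\Big| .
\]
Let $(m_N)_{N\ge1}$ be nondecreasing, with $m_1=1$ and $m_{2N}\le2m_N$. Denote by $\|\cdot\|_{\mathcal X,m}$ the norm above with $N^s$ replaced by $m_NN^s$. Young's inequality for sequences, conservation of the $L^2$ norm and Gronwall's inequality yield
\begin{equation}\label{env}
\|u(t)\|_{\mathcal X,m}\ls\|u_0\|_{\mathcal X,m}\exp\Big(C\Big|\int_0^t\Gamma\,dt'\Big|\Big).
\end{equation}
By \eqref{apr}, $\int_{-T}^T\Gamma\,dt$ is bounded in terms of $T$ and $\|u_0\|_{\mathcal X}$. In the third case this uses $\|\pd_yu_0\|_{\dot B^{3/4}}\ls\|u_0\|_{H^s}$, which holds for $s>\frac74$.

Let $u_0^n\in H^\infty$ converge to $u_0$ in $\mathcal X$, with $\|u_0^n\|_{\dot B^{7/4}}\le M$. Convolution with an approximate identity produces such a sequence. Let $u^n$ be the solutions given by Proposition \ref{smooth}. A convergent sequence has uniformly small tails, so we can choose $m_N\to\infty$ with $\sup_n\|u^n_0\|_{\mathcal X,m}<\infty$. By \eqref{env}, the part of $u^n(t)$ at frequencies above $N$ is $O(1/m_N)$ in $\mathcal X$, uniformly in $n$ and $t$. By \eqref{diff}, the sequence $u^n$ is Cauchy in $C_tL^2$. Hence it converges in $C([-T,T];\mathcal X)$.

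Call the limit $u$. The first bound in \eqref{apr} passes to $u$, and $u^nu^n_x$ converges weakly to $uu_x$ in $L^4L^2$. Thus $u$ solves \eqref{dKP}. Finally, let $u_0^n\to u_0$ be any convergent sequence of data in the set of (ii). We approximate each $u_0^n$ by smooth data so closely that both the data and the solutions are within $1/n$ in $\mathcal X$. The convergence just proved then gives continuity.
\end{proof}

\appendix

\section{Failure of local existence in $H^{7/4}$}

We show that Theorem \ref{main} fails in $H^{s,0}$ and in $H^s$ for all $s\le\frac74$. It also fails if the $\ell^1$ sum in the definition of $\dot B^{7/4}$ is replaced by an $\ell^q$ sum with $q>1$. We use the method of Lindblad \cite{L}, see also \cite{O}: a one-dimensional solution is cut off outside a domain of dependence.

\begin{theorem}\label{ill}
Let $\varepsilon>0$, $0<t_*\le1$ and $q>1$. There is a real $u_0\in C_0^\infty(\R^2)$ with
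\[
\|u_0\|_{H^{7/4}(\R^2)}+\big\|(N^{7/4}\|P_Nu_0\|_2)_N\big\|_{\ell^q}\le\varepsilon
\]
for which \eqref{dKP} has no solution $u\in C([0,t_*];L^2)$ with $u_x\in L^1L^\infty$.
\end{theorem}

\begin{proof}
Choose an odd $\phi\in C_0^\infty(-1,1)$ with $|\phi'|\le1$ and $\phi'(0)=-1$. Choose $\psi\in C_0^\infty(\R)$ equal to $1$ on $[-3,3]$. With $\delta_j=2^{-j}$, set
\[
f_j=\delta_j\,\phi(x/\delta_j)\,\psi(y/\delta_j^{1/2}),\qquad u_0=\frac1{t_*J}\sum_{j=1}^Jf_j .
\]
We have $\|f_j\|_{H^\sigma}\ls\delta_j^{7/4-\sigma}$ for $0\le\sigma\le3$. For $i\le j$ this gives
\[
|\la f_i,f_j\ra_{H^{7/4}}|\le\|f_i\|_{H^{11/4}}\|f_j\|_{H^{3/4}}\ls2^{i-j}.
\]
Also $N^{7/4}\|P_Nf_j\|_2\ls\min\big(N\delta_j,(N\delta_j)^{-1}\big)$. The two norms of $u_0$ are therefore $O(t_*^{-1}J^{-1/2})$ and $O(t_*^{-1}J^{1/q-1})$, and both are small for large $J$.

Suppose that a solution as in the statement exists. By \eqref{diff} it coincides with the smooth solution for as long as the latter exists. By \eqref{env} its norm in $B$ stays bounded there. Proposition \ref{smooth} then shows that $u\in C([0,t_*];H^\infty)$.

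Since $\phi$ is odd, $\pd_x^{-1}\pd_yu_0\in C_0^\infty$. Hence
\[
\varpi(t)=U(t)\pd_x^{-1}\pd_yu_0-\frac12\int_0^tU(t-t')\pd_y(u^2)\,dt'
\]
belongs to $C([0,t_*];H^\infty)$, and
\[
u_t+uu_x+\varpi_y=0,\qquad \varpi_x=u_y .
\]

Let $\bar u(t,x)$ solve $\bar u_t+\bar u\bar u_x=0$ with $\bar u_0(x)=u_0(x,0)$. We have $|\bar u_0'|\le1/t_*$, $\bar u_0(0)=0$ and $\bar u_0'(0)=-1/t_*$. So $\bar u$ is smooth for $0\le t<t_*$, and
\begin{equation}\label{bu}
\bar u_x(t,0)=-(t_*-t)^{-1}.
\end{equation}
Define $\xi(t,x)$ by $x=\xi+t\bar u_0(\xi)$. Then $\xi_t+\bar u\xi_x=0$, $\xi_x\ge\frac12$ and $\xi(t,0)=0$. Put
\[
\zeta=\xi(t,x)-\frac{y^2}{8(t_*-t)},\qquad w=u-\bar u .
\]
At $t=0$, the conditions $\zeta>0$ and $x<\delta_j$ imply $y^2<8\delta_j$. Thus $w(0)=0$ where $\zeta>0$. At later times $w$ is square integrable on $\{\zeta>0\}$, since $\bar u$ has bounded support in that region. It satisfies
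\[
\tfrac12\pd_t(w^2)+\tfrac12\pd_x(\bar uw^2-\varpi^2)+\pd_y(w\varpi)=\big(\tfrac12\bar u_x-u_x\big)w^2 .
\]

Let $e$ be smooth, bounded and nondecreasing, zero on $(-\infty,0]$ and positive on $(0,\infty)$. We multiply the last identity by $e(\zeta)\rho(x/L)\rho(y/L)$ and integrate. The terms in which $\rho$ is differentiated vanish as $L\to\infty$. The coefficient of $e'(\zeta)$ is
\[
\tfrac12(\zeta_t+\bar u\zeta_x)w^2-\tfrac12\zeta_x\varpi^2+\zeta_yw\varpi\le-\Big(\frac{yw}{4(t_*-t)}+\frac\varpi2\Big)^2\le0 .
\]
Gronwall's inequality on compact subintervals of $[0,t_*)$ now gives $w=0$ on $\{\zeta>0\}$. In particular $u(t,x,0)=\bar u(t,x)$ for $x>0$. By \eqref{bu}, $u_x(t,0,0)=-(t_*-t)^{-1}$, which contradicts $u\in C([0,t_*];H^\infty)$.
\end{proof}

Applying the second symmetry in \eqref{scal} to any one of these data shows that the lifespan in Theorem \ref{main} is optimal up to the value of $c$.

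\end{document}
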